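\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{maincor}{Corollary \ref{undecidable}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\km}{\Bbbk}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\PM}{\mathbb{P}}
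\newcommand{\OC}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\wt}{\widetilde}

\title[Derived equivalence is undecidable]{Derived equivalence of highest weight categories is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Highest weight categories can be recognised from their recollements, by theorems of Krause and Wiggins. We show that no effective criterion can tell when two of them have the same derived category. Over every field there is a highest weight category whose derived equivalence class cannot be recognised by an algorithm, and there is a symmetric algebra with the same property. In characteristic zero the problem is already undecidable among algebras with one fixed quiver and Cartan matrix.

The proof recovers a finitely generated monodromy group from the derived category. It rests on the fact that gradings by free groups pass across derived equivalences, which extends a theorem of Rouquier on $\ZM$-gradings.
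\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{stratification} of an abelian or triangulated category presents it as an iterated recollement \cite{BBD82} of smaller categories, its \emph{strata}; see \cite[Definition 2.4]{Wig23}. The simplest examples come from directed algebras. A finite dimensional algebra $A$ is \emph{directed} if it has a complete set of orthogonal idempotents $e_1,\dots,e_n$ such that each $e_iAe_i$ is a field and $e_iAe_j=0$ for $i<j$. Its module category is then a highest weight category \cite{CPS88}, with categories of vector spaces as strata. The derived category $D^b(A)$ is stratified by derived categories of vector spaces.

On the abelian level the recognition problem has a good answer. Krause \cite{Kra17} characterised highest weight categories by their recollements. Wiggins \cite{Wig23} extended this to $\varepsilon$-stratified categories, and proved that a category stratified by a finite poset is finite exactly when its strata are. For an algebra with a given stratification, these criteria are finite checks. Over $\overline{\QM}$ or $\overline{\FM}_p$ one can also decide whether two such categories are equivalent, since an isomorphism of basic algebras is a solution of a system of polynomial equations.

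A triangulated category, however, usually has many stratifications and many hearts. Criteria for a heart to be highest weight are given in \cite{BB26} and \cite{CW26}. This leaves the classification problem:
\begin{center}
\emph{When do two highest weight categories have equivalent derived categories?}
\end{center}
Rickard's theorem \cite{Ric89a} turns this into a search for a tilting complex, but puts no bound on the search. Complete derived invariants are known for hereditary algebras \cite{Hap88}, gentle algebras \cite{APS23} and Brauer graph algebras \cite{OZ22}. To our knowledge it has been open whether derived equivalence of finite dimensional algebras is decidable. We prove that it is not. This is the analogue for derived categories of Markov's theorem on the homeomorphism problem \cite{Mar58}.

\subsection{Outline and explanation of main results}

Write $\Lambda(A)=A\ltimes A^*$ for the trivial extension of $A$ by its dual. It is a symmetric algebra. Fix a finitely presented group $\Gamma_0$ with unsolvable word problem; one exists by the Novikov--Boone theorem.

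\begin{mainthm}
Let $\km_0$ be $\QM$ or $\FM_p$. There is an algorithm that assigns to each word $u$ in the generators of $\Gamma_0$ a directed $\km_0$-algebra $A_u$ such that, for every field $\km\supset\km_0$, the following are equivalent:
\begin{enumerate}
\item $u=1$ in $\Gamma_0$.
\item $A_u\otimes\km$ and $A_1\otimes\km$ are derived equivalent.
\item $\Lambda(A_u)\otimes\km$ and $\Lambda(A_1)\otimes\km$ are derived equivalent.
\end{enumerate}
All $A_u$ have the same number of simple modules. If $\km_0=\QM$, they have the same quiver and Cartan matrix, and only four of their defining relations depend on $u$.
\end{mainthm}

\begin{maincor}
Let $\km$ be any field. No algorithm decides whether a directed $\km$-algebra, given by structure constants in the prime field, is derived equivalent to $A_1\otimes\km$. The same holds for symmetric algebras and $\Lambda(A_1)\otimes\km$.
\end{maincor}

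In particular, no computable family of invariants classifies highest weight categories up to derived equivalence (Corollary \ref{noinvariants}).

In Section \ref{construction} we glue $N$ copies of a category $K$ using a tuple $g=(g_1,\dots,g_N)$ of automorphisms of $K$. Mutation of the strata acts on tuples by a Hurwitz move. This move preserves the \emph{monodromy group}, which is generated by the elements $g_j^{-1}g_i$.

The main difficulty is to control derived equivalences that need not come from mutations. In Section \ref{gradings} we prove that a module without self-extensions over an algebra graded by a free group is gradable (Theorem \ref{gradable}). Hence every derived equivalence lifts to the associated covers. In Section \ref{zero} the strata are Kronecker algebras, and we read off the monodromy group from the Hochschild cohomology of the cover. Linear groups over a finite field are finite, so in Section \ref{positive} we instead use automorphisms of rational varieties, and read off the group from the graded Cartan matrix. Section \ref{results} encodes the word problem in the monodromy group.

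Several ingredients are borrowed. The groups we use are Mihailova's fibre products \cite{Mih58}, whose isomorphism problem was shown to be unsolvable by Miller \cite{Mil71}. The closest earlier result that we know is the undecidability of Hurwitz equivalence, due to Liberman and Teicher \cite{LT05}. The algebra $B$ of Section \ref{construction} generalises Bondal's quiver (see \cite{Kuz13}). The link between mutations for gentle algebras and Hurwitz moves appears in \cite{CHS23}. Proposition \ref{slide} adapts the partial conjugation trick for Lefschetz fibrations (see \cite{Aur05}). Transfer of $\ZM$-gradings is due to Rouquier \cite{Rou11}; see also \cite{HS01}. Derived equivalences of covers were studied by Asashiba \cite{Asa97} and, for piecewise hereditary algebras, by Le Meur \cite{LM11}. We pass from $\ZM$ to free groups by a tower argument modelled on Howie's \cite{How81}.

\section{Preliminaries}\label{prelim}

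Algebras are finite dimensional over a field $\km$, modules are right modules, and equivalences are $\km$-linear. Two algebras are derived equivalent if and only if one is the endomorphism algebra of a tilting complex over the other \cite{Ric89a}. Derived equivalence is preserved by extension of the base field, and by passage to trivial extensions \cite[Theorem 3.1]{Ric89b}.

A dg functor is a \emph{Morita equivalence} if it is a quasi-isomorphism on morphism complexes and its image generates the target under shifts, cones and summands. Such a functor induces an equivalence of derived categories \cite{Kel94} and a natural isomorphism of Hochschild cohomology rings \cite{Kel03,Toe07}. For an ordinary linear category, $\HH^0$ is the centre and $\HH^1$ is the space of derivations modulo inner ones. An inner derivation is the commutator with an arbitrary family of endomorphisms of the objects.

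\subsection{Gradings and covers}

Let $G$ be a group. Fix a complete set of orthogonal primitive idempotents of a basic algebra $A$, and call them the \emph{vertices}. We consider $G$-gradings of $A$ in which the vertices have degree $1$.

For a graded module $M$ and $\gamma\in G$, the \emph{translate} $\gamma M$ is defined by $(\gamma M)_{\gamma\alpha}=M_\alpha$. A map $M\to M'$ has \emph{degree} $\gamma$ if it preserves degrees as a map $\gamma M\to M'$. The \emph{cover} $\wt A$ is the category whose objects are the graded modules $(e,\alpha)=\alpha(eA)$, for $e$ a vertex, and whose morphisms are the degree preserving maps:
\[
\wt A\bigl((e,\alpha),(f,\beta)\bigr)=(fAe)_{\beta^{-1}\alpha}.
\]
The group $G$ acts on $\wt A$ by translation, and hence on $\HH^*(\wt A)$. To \emph{regrade} $A$ is to choose $c_e\in G$ for each vertex, and to replace each degree $\gamma$ on $fAe$ by $c_f^{-1}\gamma c_e$. Regrading does not change the cover, up to $G$-equivariant isomorphism.

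Let $P$ be the rational Grothendieck group of perfect complexes over $\wt A$, with Euler form $\chi$. Let $P^\vee$ be the space of linear forms on $P$ that vanish on all but finitely many translates of each element. The \emph{Cartan module} of $A$ is the $G$-module
\[
\Car(A)=\cok\bigl(P\to P^\vee,\ y\mapsto\chi(-,y)\bigr).
\]

A \emph{graded tilting complex} is a bounded complex of finitely generated graded projective modules that becomes a tilting complex when the grading is forgotten.

\begin{lemma}\label{generate}
The translates of a graded tilting complex $T$ generate the perfect complexes of graded modules as a thick subcategory.
\end{lemma}

\begin{proof}
For any complex $M$ of graded modules we have
\[
\Hom^*_A(T,M)=\bigoplus_\gamma\Hom^*_{\mathrm{gr}}(\gamma T,M).
\]
If this vanishes then $M$ is acyclic. So the translates are compact generators of the graded derived category, and they generate its compact objects by \cite{Nee92}.
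\end{proof}

\section{Stratified categories with prescribed monodromy}\label{construction}

In this section we construct our categories and the derived equivalences between them. The field $\km$ is arbitrary, and $N\geq 3$.

Let $S=\km\times\km$, with primitive idempotents $a$ and $b$. Let $B$ be the algebra of lower triangular $N\times N$ matrices over $S$ whose diagonal entries lie in $\km\cdot 1$. It has a basis consisting of the vertices $e_i$ and the elements $a_{ji},b_{ji}\in e_jBe_i$ for $i<j$.

\begin{defn}
For $g\in G^N$, let $B(g)$ be the algebra $B$ with the grading
\[
\deg a_{ji}=1,\qquad \deg b_{ji}=g_j^{-1}g_i .
\]
The \emph{monodromy group} $H(g)\subset G$ is the subgroup generated by these degrees. Write $\sim$ for the equivalence relation on $G^N$ generated by the moves
\begin{equation}\label{move}
(\dots,x,y,\dots)\longmapsto(\dots,xy^{-1}x,\,x,\dots)
\end{equation}
on adjacent entries.
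\end{defn}

\begin{lemma}\label{mutation}
If $g'$ is obtained from $g$ by a move \eqref{move}, then $B(g)$ has a graded tilting complex whose graded endomorphism algebra is $B(g')$.
\end{lemma}

\begin{proof}
Put $P_l=e_lB$. The inclusion $B\subset M_N(S)$ gives a functor $\Phi$ to $S$-modules with $\Phi(P_l)=S$. It is bijective on $\Hom(P_l,P_m)$ for $l<m$. Grade $\Phi(P_l)$ by placing $a$ in degree $1$ and $b$ in degree $g_l^{-1}$. Then $\Phi$ preserves the degrees of maps.

Let $x=g_i$ and $y=g_{i+1}$. Consider the complex, in cohomological degrees $0$ and $1$,
\[
L=\bigl(P_i\oplus y^{-1}xP_i\xrightarrow{\ (a,\,b)\ }P_{i+1}\bigr).
\]
This is the left mutation of $P_{i+1}$ through $P_i$. So
\[
P_1,\dots,P_{i-1},\ x^{-1}yL,\ P_i,\ P_{i+2},\dots,P_N
\]
is a full exceptional sequence. The differential of $\Phi(L)$ is surjective. Its kernel is spanned by $b$ in the first summand and $a$ in the second, and so is isomorphic to $S$. Thus $\Phi(x^{-1}yL)$ is quasi-isomorphic to $S$, with $a$ in degree $1$ and $b$ in degree $x^{-1}yx^{-1}=(xy^{-1}x)^{-1}$.

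We claim that $\Phi$ is bijective on $\Hom^*$ from any member of the new sequence to any later member. For every pair other than $(L,P_i)$, it is already bijective on each term of the Hom complex. The space $\Hom^*(L,P_i)$ is spanned by the two projections, and $\Phi$ sends these to $b$ and $a$ in $\End_S(S)$. This proves the claim.

It follows that the sum of the new sequence is a tilting complex with endomorphism algebra $B$. Reading degrees through $\Phi$ gives the grading $B(g')$.
\end{proof}

Now let $G$ act by automorphisms on a dg category $K$. For a dg category $\CC$ with $G$-graded morphism complexes, let $K\rtimes\CC$ have as objects the pairs $(E,M)$ with $E\in K$ and $M\in\CC$, and put
\[
\Hom\bigl((E,M),(E',M')\bigr)=\bigoplus_{\gamma\in G}K(\gamma E,E')\otimes\CC(M,M')_\gamma .
\]
Composition is $(x'\otimes f')(x\otimes f)=\pm\, x'\gamma'(x)\otimes f'f$ for $f'$ of degree $\gamma'$, with the Koszul sign. We regard $B(g)$ as a category with objects $1,\dots,N$. The derived category of $K\rtimes B(g)$ is then stratified by $N$ copies of the derived category of $K$. If $K$ is an algebra, so is $K\rtimes B(g)$.

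\begin{prop}\label{hurwitz}
If $g\sim g'$, then $K\rtimes B(g)$ and $K\rtimes B(g')$ have equivalent derived categories.
\end{prop}

\begin{proof}
We may assume that $g'$ is obtained by one move. Let $\CC$ be the dg category of bounded complexes of finitely generated graded projective $B(g)$-modules, with maps of all degrees. Let $\mathcal T\subset\CC$ be the full subcategory on the $N$ summands of the tilting complex in Lemma \ref{mutation}.

In $K\rtimes\CC$ there are isomorphisms $(E,M)\simeq(\gamma E,\gamma M)$. For fixed $E$, the assignment $M\mapsto(E,M)$ is a dg functor on degree preserving maps. By Lemma \ref{generate}, both inclusions
\[
K\rtimes B(g)\subset K\rtimes\CC\supset K\rtimes\mathcal T
\]
are therefore Morita equivalences. The quasi-equivalences $\mathcal T\leftarrow\tau_{\leq0}\mathcal T\to B(g')$ respect the $G$-grading, so they remain quasi-equivalences after applying $K\rtimes-$.
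\end{proof}

The next proposition is our source of equivalent tuples.

\begin{prop}\label{slide}
Let $H\subset G$ be generated by $h_1,\dots,h_r$. Let $\mathbf x$ be a tuple in $H$ whose entries include $1$, all $h_i$, and all $h_ih_j$. Then
\[
(\mathbf x,z,z)\sim(\mathbf x,1,1)\qquad\text{for every } z\in[H,H].
\]
\end{prop}

\begin{proof}
Two moves give each of the relations
\begin{equation}\label{pairmoves}
(z,z,x)\sim(x,z,z),\qquad (x,z,z)\sim(xz^{-1}x,\,xz^{-1}x,\,x).
\end{equation}
Let $\Sigma$ be the group of permutations $\sigma$ of the set $H$ such that $(\mathbf x,z,z)\sim(\mathbf x,\sigma z,\sigma z)$ for all $z$. By \eqref{pairmoves}, $\Sigma$ contains $z\mapsto xz^{-1}x$ for each entry $x$ of $\mathbf x$. Since $1$ is an entry, $\Sigma$ also contains $\sigma_x\colon z\mapsto xzx$.

Write $r_c(z)=zc$. The elements $c\in H$ with $r_c\in\Sigma$ form a subgroup $C$. A direct computation gives
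\[
\sigma_x^{\mp1}\,r_c\,\sigma_x^{\pm1}=r_{x^{\pm1}cx^{\mp1}},\qquad
\sigma_{h_ih_j}^{-1}\,\sigma_{h_i}\,\sigma_{h_j}=r_{h_jh_ih_j^{-1}h_i^{-1}} .
\]
So $C$ is normal in $H$ and contains the commutators of the generators. Hence $C\supset[H,H]$.
\end{proof}

\subsection{The standard grading}\label{standard}

Let $F$ be the free group on $t_2,\dots,t_N$, and put $t_1=1$. The $F$-grading $B(t)$ induces an $F$-grading on $K\rtimes B(g)$, which we call \emph{standard}. The homomorphism
\[
\rho\colon F\to G,\qquad \rho(t_i)=g_1^{-1}g_i,
\]
has image $H(g)$. Let $\wt B$ be the cover of $B(t)$. Its quiver is the universal cover of the quiver of $B$, and so is a tree.

The cover of $K\rtimes B(g)$ has objects $(E,i,\alpha)$ with $\alpha\in F$. There is a fully faithful functor
\begin{equation}\label{untwist}
\bigl(K\rtimes B(g)\bigr)^{\sim}\longrightarrow K\otimes\wt B,\qquad (E,i,\alpha)\longmapsto\bigl(\rho(\alpha)E,(i,\alpha)\bigr).
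\end{equation}
It sends a morphism $x\otimes c$ with target $(E',j,\beta)$ to $\rho(\beta)(x)\otimes c$. It is equivariant when $F$ acts on $K$ through $\rho$ and on $\wt B$ by translation.

\section{Gradings by free groups}\label{gradings}

In this section we lift derived equivalences to covers. In Sections \ref{gradings}--\ref{positive}, the field $\km$ is algebraically closed. Call a module $M$ \emph{rigid} if it is finite dimensional and $\Ext^1(M,M)=0$.

The following lemma is known (compare \cite{Rou11}). We recall its proof.

\begin{lemma}\label{Zgradable}
A rigid module $M$ over a $\ZM$-graded algebra $A$ is gradable.
\end{lemma}

\begin{proof}
The group $\GL(M)\times\km^\times$ acts on the variety of module structures on the vector space $M$, the second factor acting through the grading of $A$. By Voigt's lemma \cite{Gab75}, the $\GL(M)$-orbit of $M$ is open. The connected group $\km^\times$ preserves each irreducible component, and a component contains at most one open orbit. So $\km^\times$ preserves the orbit of $M$.

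The stabiliser of $M$ therefore maps onto $\km^\times$. It has a one-parameter subgroup whose projection is $t\mapsto t^m$ for some $m>0$. The weight spaces of this subgroup, suitably indexed, satisfy $M_rA_s\subset M_{r+ms}$. Placing $M_r$ in degree $\lfloor r/m\rfloor$ gives a grading.
\end{proof}

\begin{thm}\label{gradable}
A rigid module $M$ over an algebra $A$ graded by a free group $F$ is gradable.
\end{thm}

\begin{proof}
We may assume that $M$ is indecomposable. For a subgroup $U\subset F$, a \emph{$U$-grading} is a decomposition $M=\bigoplus_{x\in U\backslash F}M_x$ with $M_xA_\gamma\subset M_{x\gamma}$ and $M_U\neq0$. There is a trivial one with $U=F$. Choose $U$ and a $U$-grading with as many nonzero summands as possible.

\emph{Step 1. Shrinking $U$.} Let $\Theta$ be the finite graph whose vertices are the cosets $x$ with $M_x\neq0$, with an edge $(x,\gamma)$ from $x$ to $x\gamma$ whenever $M_xA_\gamma\neq0$. It is connected because $M$ is indecomposable. The \emph{label} of a walk is the product of the elements $\gamma^{\pm1}$ along it.

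Let $c_x$ be the label of a chosen walk from the vertex $U$ to $x$, with $c_U=1$. The labels of the closed walks at $U$ form a subgroup $U_0\subset U$, generated by the elements
\[
u_{x,\gamma}=c_x\gamma c_{x\gamma}^{-1}
\]
for the edges $(x,\gamma)$. Indexing $M_x$ by $U_0c_x$ gives a $U_0$-grading with the same summands. So we may assume $U=U_0$. If $U=1$ we are done. Otherwise $U$ is a nontrivial free group, and there is a surjection $\psi\colon U\to\ZM$.

\emph{Step 2. An auxiliary algebra.} For each edge let $A'_{x,\gamma}$ be the image of $A_\gamma$ in $\Hom_\km(M_x,M_{x\gamma})$. The external direct sum $A'=\bigoplus A'_{x,\gamma}$ is an algebra under composition, and $M$ is an $A'$-module. The algebra $A'$ contains the projections $p_x$ onto the summands $M_x$, and there is a natural homomorphism $A\to A'$. Giving $A'_{x,\gamma}$ the degree $\psi(u_{x,\gamma})$ makes $A'$ a $\ZM$-graded algebra.

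The $A'$-module $M$ is rigid. Indeed, a self-extension over $A'$ has an $A$-linear section $s$. Since $F$ permutes the cosets, $\sum_xp_xsp_x$ is again an $A$-linear section. It commutes with all the $p_x$, so it is $A'$-linear.

\emph{Step 3. Refinement.} By Lemma \ref{Zgradable}, $M$ is gradable over $A'$. Each $p_x$ has degree $0$, so $M_x=\bigoplus_nM_{x,n}$. After a shift, $M_{U,0}\neq0$. Index $M_{x,n}$ by the coset $(\ker\psi)\,vc_x$, where $\psi(v)=n$. This is a $(\ker\psi)$-grading of $M$.

By maximality, each $M_x$ lies in a single degree $n_x$. Then $\psi(u_{x,\gamma})=n_{x\gamma}-n_x$ for every edge. So $\psi$ vanishes on the label of every closed walk, that is, on $U$. This is a contradiction.
\end{proof}

\begin{cor}\label{transfer}
Let $A$ and $A'$ be derived equivalent basic algebras, and let $A$ be graded by a free group $F$. Then $A'$ has an $F$-grading for which there are $F$-equivariant isomorphisms
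\[
\HH^*(\wt A)\simeq\HH^*(\wt{A'}),\qquad \Car(A)\simeq\Car(A').
\]
The first is an isomorphism of rings.
\end{cor}

\begin{proof}
Let $T=\bigoplus_fT_f$ be a tilting complex over $A$ with endomorphism algebra $A'$, decomposed according to the vertices $f$ of $A'$. A complex of bounded length is a module over $A\otimes D$, where $D$ is a linear quiver algebra with radical square zero. This algebra is $F$-graded through $A$. A self-extension of $T_f$ splits termwise, so its group of self-extensions is $\Hom(T_f,T_f[1])=0$. By Theorem \ref{gradable}, each $T_f$ is gradable.

Thus $T$ is a graded tilting complex, and $A'=\End(T)$ inherits a grading. Let $\CC$ be the dg category of bounded complexes of finitely generated graded projectives, with degree preserving maps. Let $\mathcal T$ be its full subcategory on the translates of the $T_f$. By Lemma \ref{generate}, the functors
\[
\wt A\longrightarrow\CC\longleftarrow\mathcal T\longleftarrow\tau_{\leq0}\mathcal T\longrightarrow\wt{A'}
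\]
are $F$-equivariant Morita equivalences. They induce both isomorphisms.
\end{proof}

\subsection{Universal gradings}

From now on $F$ is the free group of Section \ref{standard}. It is nonabelian and of finite rank.

\begin{defn}
An $F$-grading of an algebra is \emph{connected} if the degree $1$ subalgebra is connected and the degrees generate $F$. A connected grading is \emph{universal} if every $F$-grading of the algebra is, after regrading, obtained from it by applying an endomorphism of $F$ to the degrees.
\end{defn}

A grading of $A$ extends to $\Lambda(A)$ by $(A^*)_\gamma=(A_{\gamma^{-1}})^*$. The cover $\wt\Lambda(A)$ has the same objects as $\wt A$, and its morphism spaces are $\wt A(X,Y)\oplus\wt A(Y,X)^*$.

\begin{prop}\label{invariance}
Let $A$ and $A'$ be directed algebras, $A$ with a connected grading and $A'$ with a universal grading. Suppose that $\Lambda(A)$ and $\Lambda(A')$ are derived equivalent. Then, after twisting by an automorphism of $F$, there are isomorphisms of $F$-modules
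\[
\HH^1(\wt\Lambda(A))\simeq\HH^1(\wt\Lambda(A')),\qquad \Car(\Lambda(A))\simeq\Car(\Lambda(A')).
\]
\end{prop}

\begin{proof}
Give $\Lambda'=\Lambda(A')$ the grading provided by Corollary \ref{transfer}. We must show that it is the given grading, up to regrading and an automorphism of $F$.

If $e\neq f$ and $fA'e\neq0$, then $f\Lambda'e=fA'e$, because $A'$ is directed. So $A'$ is a graded subalgebra. After regrading, its grading is obtained from the universal one by an endomorphism $\pi$ of $F$.

For $e\neq f$, let $c\in fA'e$ and $\varphi\in e\Lambda'f$ be homogeneous with $\varphi(c)=1$. Then $\varphi c=e^*$ and $c\varphi=f^*$, where $e^*$ is the functional dual to $e$. So each $e^*$ is homogeneous, say of degree $z_e$, and
\begin{equation}\label{socle}
z_e=\deg\varphi\cdot\deg c,\qquad z_f=\deg c\cdot\deg\varphi .
\end{equation}
The degree $1$ subalgebra of $A'$ is connected, so all the $z_e$ are equal to a single element $z$. By \eqref{socle}, $z$ commutes with $\pi(F)$, and all degrees of $\Lambda'$ lie in $\langle\pi(F),z\rangle$.

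The cover of $\Lambda(A)$ is connected and has local endomorphism rings. So its centre has no nontrivial idempotents. The same then holds for the cover of $\Lambda'$, which forces $\langle\pi(F),z\rangle=F$. Hence $z$ is central, so $z=1$ and $\pi$ is surjective. A surjective endomorphism of a free group of finite rank is an automorphism. Finally, \eqref{socle} with $z=1$ shows that $(A')^*$ carries the dual grading.
\end{proof}

\section{Linear monodromy}\label{zero}

In this section $V$ is a vector space of finite dimension at least $2$. Let $K$ be the Kronecker algebra with vertices $0,1$ and space of arrows $V$ from $0$ to $1$. The group $\GL(V)$ acts on $K$. For $g\in\GL(V)^N$ put
\[
A(g)=K\rtimes B(g).
\]
This is a directed algebra with vertices $(i,s)$, where $1\leq i\leq N$ and $s\in\{0,1\}$. It has a space of arrows $V_i=V$ from $(i,0)$ to $(i,1)$, and arrows $a,b$ from $(i,s)$ to $(i+1,s)$. Composing from right to left, the relations are
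\begin{equation}\label{relations}
ab=ba=0,\qquad av=va,\qquad bv=(g_{i+1}^{-1}g_iv)\,b\qquad(v\in V_i).
\end{equation}

Say that a subgroup of $\GL(V)$ is \emph{strongly irreducible} if all its subgroups of finite index act irreducibly.

\begin{lemma}\label{universallinear}
If $H(g)$ is strongly irreducible, then the standard grading of $A(g)$ is universal.
\end{lemma}

\begin{proof}
The standard grading is connected. Consider any other $F$-grading.

We first show that the arrows $a$ and $b$ are homogeneous. Let $X$ and $Y$ be the spaces of arrows $(i,s)\to(i+1,s)$ and $(i+1,s)\to(i+2,s)$. Both are copies of $S$, and composition is multiplication in $S$. Let $y_1,y_2$ be a homogeneous basis of $Y$.

If neither $y_r$ is invertible in $S$, then the kernels of multiplication by $y_1$ and $y_2$ on $X$ are the lines $\km a$ and $\km b$. These lines are therefore graded. Otherwise, say $y_1$ is invertible. Then multiplication by $y_1^{-1}y_2$ maps $X_\alpha$ to $X_{\delta\alpha}$ for a fixed $\delta\in F$. This operator is not nilpotent and $F$ is torsion free, so $\delta=1$. Its eigenspaces $\km a$ and $\km b$ are therefore graded. The same argument applies with $X$ and $Y$ exchanged. Since $N\geq3$, this covers all the arrows $a,b$.

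Let $\mathcal D_i$ be the set of nonzero homogeneous components of $V_i$, regarded as subspaces of $V$. Composition with $a$ or $b$ is injective on $V_i$ and on $V_{i+1}$, and translates degrees. So \eqref{relations} gives
\[
\mathcal D_{i+1}=\mathcal D_i,\qquad \mathcal D_{i+1}=g_{i+1}^{-1}g_i\,\mathcal D_i .
\]
Thus $H(g)$ permutes the finite set $\mathcal D_1$. By strong irreducibility, each $V_i$ lies in a single degree.

After regrading, all the $V_i$ and all the arrows $a$ with $s=0$ have degree $1$. By \eqref{relations}, the remaining arrows $a$ have degree $1$, and the degree $\gamma_i$ of $b\colon(i,s)\to(i+1,s)$ is independent of $s$. The elements $t_{i+1}^{-1}t_i$ form a basis of $F$, and $t_{i+1}^{-1}t_i\mapsto\gamma_i$ is the required endomorphism.
\end{proof}

\begin{lemma}\label{HH}
For every $g$ there is an isomorphism of $F$-modules
\[
\HH^1\bigl(\wt\Lambda(A(g))\bigr)\simeq\End(V)/\km\ \oplus\ \km .
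\]
Here $F$ acts on the first summand by conjugation through $\rho$, and trivially on the second.
\end{lemma}

\begin{proof}
Write $A=A(g)$. By \eqref{untwist}, $\wt A=K\otimes\wt B$.

A derivation of $\wt A$ multiplies each arrow in the two copies of $\wt B$ by a scalar. The quiver of $\wt B$ is a tree, so we can make these scalars zero by subtracting an inner derivation. What remains is an endomorphism of $V$ at each vertex of the tree. These endomorphisms agree at adjacent vertices, because $V$ commutes with the arrows of $\wt B$. Conversely, every endomorphism of $V$ defines a derivation, which is inner exactly when the endomorphism is scalar. So $\HH^1(\wt A)=\End(V)/\km$, with the stated action.

Since $\wt A$ is directed, every derivation of $\wt\Lambda(A)$ preserves $\wt A$. Restriction to $\wt A$ has the equivariant section $\partial\mapsto\partial\oplus(-\partial^*)$. A derivation in the kernel of restriction preserves $\wt A^*$, since each $e^*$ is a product $\varphi c$ as above. It is therefore a bimodule endomorphism of $\wt A^*$, and by duality an element of $\HH^0(\wt A)=\km$. The elements $e^*$ are central, so the inner derivations of $\wt\Lambda(A)$ are the images under the section of those of $\wt A$. The result follows.
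\end{proof}

\begin{thm}\label{linearinvariant}
Let $g,g'\in\GL(V)^N$, with $H(g')$ strongly irreducible. If $\Lambda(A(g))$ and $\Lambda(A(g'))$ are derived equivalent, then $H(g)$ and $H(g')$ have isomorphic images in $\PGL(V)$.
\end{thm}

\begin{proof}
The group $\PGL(V)$ acts faithfully on $\End(V)/\km$. Indeed, if $h$ acts trivially and $x$ is nilpotent, then $hxh^{-1}$ is nilpotent and differs from $x$ by a scalar, so it equals $x$. Nilpotent elements generate $\End(V)$, so $h$ is scalar.

By Lemma \ref{HH}, the image of $H(g)$ in $\PGL(V)$ is therefore the group by which $F$ acts on $\HH^1(\wt\Lambda(A(g)))$, and likewise for $g'$. Now apply Proposition \ref{invariance} and Lemma \ref{universallinear}.
\end{proof}

\section{Geometric monodromy}\label{positive}

This section is needed only in positive characteristic. Let $X$ be a smooth connected projective variety such that:
\begin{enumerate}
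\item[(X1)] $\dim X$ is even and $H^0(X,T_X)=0$.
\item[(X2)] $X$ has a full strong exceptional sequence of line bundles, with direct sum $\EC$.
\end{enumerate}
Let $K$ be the dg enhancement of $D^b(X)$ by complexes of injective sheaves. The group $\Aut(X)$ acts on $K$ by direct image.

For $g\in\Aut(X)^N$, choose line bundles $L_1,\dots,L_N$ one after another, each sufficiently ample, and put $E_i=\EC\otimes L_i$. By Serre's theorems we can arrange the following for all $i<j$: from each line bundle summand of $E_i\oplus(g_j^{-1}g_i)_*E_i$ to each line bundle summand of $E_j$, there is a nonzero map and there are no higher extensions.

The objects $(E_i,i)$ of $K\rtimes B(g)$ then form a tilting object. Its endomorphism algebra $A(X,g)$ is directed. It has diagonal blocks $K_i=\End(E_i)\simeq\End(\EC)$. For $i<j$ its $(j,i)$ block is $M^a_{ji}\oplus M^b_{ji}$, where
\[
M^a_{ji}=\Hom(E_i,E_j),\qquad M^b_{ji}=\Hom\bigl((g_j^{-1}g_i)_*E_i,E_j\bigr).
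\]
By Proposition \ref{hurwitz}, its derived category depends only on $X$ and the class of $g$ under $\sim$. Its standard grading is connected.

\begin{lemma}\label{universalgeometric}
If the entries of $g$ are distinct, then the standard grading of $A(X,g)$ is universal.
\end{lemma}

\begin{proof}
We have $\HH^1(K_i)=\HH^1(X)=0$, because $H^0(T_X)=H^1(\OC_X)=0$. Comparing dimensions shows that the identity component of $\Aut(K_i)$ consists of inner automorphisms.

Consider any $F$-grading of $A(X,g)$. Choose homogeneous arrows for $K_i$, and regrade so that the arrows in a spanning tree have degree $1$. Suppose the degrees of $K_i$ generate a nontrivial subgroup. A surjection from this subgroup to $\ZM$ gives a nontrivial action of $\km^\times$ on $K_i$ that fixes the vertices and the tree. This action is by inner automorphisms. But an inner automorphism fixing the vertices is conjugation by a linear combination of vertices, and is trivial if it also fixes the tree. This contradiction shows that, after regrading, each $K_i$ lies in degree $1$.

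The homogeneous components of the $(j,i)$ block are now $K_j$-$K_i$-bimodules. The tilting bundle $E_i\boxtimes E_j^\vee$ identifies $D^b(X\times X)$ with the derived category of such bimodules. Under this equivalence, $M^a_{ji}$ and $M^b_{ji}$ correspond to the structure sheaves of the diagonal and of the graph of $g_j^{-1}g_i\neq1$. So the block has endomorphism algebra $\km\times\km$. It follows that each of $M^a_{ji}$ and $M^b_{ji}$ lies in a single degree.

The products $M^a_{lj}M^a_{ji}$ and $M^b_{lj}M^b_{ji}$ are nonzero. So all degrees are determined by those with $j=i+1$. Regrading whole blocks, we can put every $M^a_{i+1,i}$ in degree $1$. The required endomorphism is then $t_{i+1}^{-1}t_i\mapsto\deg M^b_{i+1,i}$.
\end{proof}

Let $U=K_0(X)\otimes\QM$, with $F$ acting through $\rho$.

\begin{lemma}\label{cartan}
A simple $F$-module is a composition factor of a finite dimensional submodule of $\Car(\Lambda(A(X,g)))$ if and only if it is a composition factor of $U$.
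\end{lemma}

\begin{proof}
Let $\Theta$ be the graph with vertex set $F\sqcup F$ in which the object $(i,\alpha)$ of $\wt B$ is an edge from $\alpha$ in the first copy to $\alpha t_i^{-1}$ in the second. It is the universal cover of the graph with two vertices and $N$ edges between them, so it is a tree. Let $\partial\colon C_1\to C_0$ be its rational chain complex, and let $\beta$ be the Cartan matrix of $\wt B$.

Between two distinct objects of $\wt B$ that share a vertex of $\Theta$, there is a one-dimensional space of morphisms in exactly one direction. Between other distinct objects there are no morphisms. Therefore
\[
\beta+\beta^T=\partial^T\partial .
\]
The maps $\partial$ and $\partial^T$ are injective, and $\cok\partial$ is the trivial module $\QM$. So there is an exact sequence
\begin{equation}\label{ends}
0\to\QM\to\cok(\partial^T\partial)\to H^1_c(\Theta;\QM)\to0 .
\end{equation}

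The last term is the space of locally constant functions on the ends of $\Theta$, modulo constants. A finite dimensional submodule of it defines a finite $F$-invariant partition of the ends into open sets. A subgroup of finite index preserves each part, and has dense orbits on the ends. So the submodule is zero. By contracting with $W^*$, we see that $W\otimes H^1_c(\Theta;\QM)$ also has no nonzero finite dimensional submodule, for any finite dimensional $F$-module $W$.

By \eqref{untwist}, the rational Grothendieck group of projectives over the cover of $A(X,g)$ is $U\otimes C_1$, with Euler form $\chi_X\otimes\beta$. Passing to the trivial extension adds to this form its transpose. By Serre duality $\chi_X(w,v)=\chi_X(v,sw)$, where $s$ is multiplication by $[\omega_X]$; here we use that $\dim X$ is even. Identifying $U^*$ with $U$ through $\chi_X$, we obtain
\[
\Car(\Lambda(A(X,g)))\simeq\cok\bigl(1\otimes\beta+s\otimes\beta^T\bigr).
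\]

The operator $s$ is unipotent and commutes with $F$. Filter $U$ by $U_r=\ker(s-1)^r$. On each $(U_r/U_{r-1})\otimes C_1$ the above map is $1\otimes\partial^T\partial$, which is injective. So the Cartan module has a filtration with quotients $(U_r/U_{r-1})\otimes\cok(\partial^T\partial)$.

By \eqref{ends} and the discussion after it, every composition factor of a finite dimensional submodule occurs in $U$. Moreover $U_1$ is itself a submodule. Every composition factor of $U$ occurs in $U_1$, since $(s-1)^{r-1}$ embeds $U_r/U_{r-1}$ in $U_1$.
\end{proof}

Let $\overline H(X,g)$ be the group by which $H(g)$ acts on the semisimplification of $U$. Proposition \ref{invariance} and the two lemmas give the following result.

\begin{thm}\label{geometricinvariant}
Let $X$ and $X'$ satisfy \textup{(X1)} and \textup{(X2)}. Let $g\in\Aut(X)^N$, and let $g'\in\Aut(X')^N$ have distinct entries. If $\Lambda(A(X,g))$ and $\Lambda(A(X',g'))$ are derived equivalent, then $\overline H(X,g)\simeq\overline H(X',g')$. \qed
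\end{thm}

\subsection{Harbourne surfaces}

We use the following theorem of Harbourne \cite{Har85}; see also the Main Theorem of \cite{CD12}. Over an algebraically closed field of positive characteristic, let $Y$ be the blow-up of $\PM^2$ at ten distinct smooth points of an irreducible cuspidal cubic. If $Y$ has no $(-2)$-curves, then the image of $\Aut(Y)$ in $\Aut(\Pic Y)$ has finite index in the Weyl group $W(E_{10})$.

\begin{lemma}\label{harbourne}
Let $E$ be a free group of finite rank. Over $\overline\FM_p$ there is a variety $X$ satisfying \textup{(X1)} and \textup{(X2)}, with an action of $E\times E$ that is faithful on $K_0(X)\otimes\QM$.
\end{lemma}

\begin{proof}
Let $C$ be the cuspidal curve of arithmetic genus one. Then $\Pic^0(C)$ is the additive group of $\overline\FM_p$. Choose smooth points $p_1,\dots,p_{10}$ and a class $\ell$ of degree $3$ such that the ten classes $\ell-p_1-p_2-p_3$ and $p_i-p_{i+1}$ are linearly independent over $\FM_p$. Embed $C$ in $\PM^2$ by $\ell$, and let $Y$ be the blow-up at the ten points.

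Restriction to the strict transform of $C$ gives a map $K_Y^\perp\to\Pic^0(C)$ with kernel $pK_Y^\perp$. A $(-2)$-curve would be disjoint from this anticanonical curve. Its class would lie in the kernel, so its self-intersection would be divisible by $p^2$. Hence there is no such curve. In particular, no three of the points are collinear. So $Y$ has no nonzero vector fields, and $\Aut(Y)$ acts faithfully on $\Pic Y$.

The group $W(E_{10})$ is a lattice in $O(1,9)$. By Harbourne's theorem, $\Aut(Y)$ therefore contains a nonabelian free group, and hence a copy of $E$.

Let $\ell$ now denote the class of a line on $Y$, and let $D_i$ be the exceptional curves. The sequence $\OC,\OC(D_1),\dots,\OC(D_{10}),\OC(\ell),\OC(2\ell)$ is full, strong and exceptional \cite{Kin97}. Take $X=Y\times Y$, with the external products of these bundles.
\end{proof}

\section{Undecidability}\label{results}

In this section we encode the word problem of $\Gamma_0$ in a monodromy group.

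\subsection{Fibre products}

A group is \emph{Hopfian} if it is not isomorphic to a proper quotient of itself. Miller and Schupp \cite{MS71} proved that every finitely presented group embeds in a finitely presented Hopfian group. Embed the free product $\Gamma_0*\langle y\rangle$, with $y$ of infinite order, in such a group $\Gamma$.

Write $\Gamma=E/R$. Here $E$ is free on a finite set containing $y$ and the generators of $\Gamma_0$, and $R$ is the normal closure of finitely many relators. We have $R\neq1$, since $\Gamma$ has unsolvable word problem.

For a word $u$ in the generators of $\Gamma_0$, let $R_u$ be the normal closure of $R$ and $[u,y]$. Put
\[
z_u=([u,y],1),\qquad H_u=\{(v,w)\in E\times E\mid vR_u=wR_u\}.
\]
The group $H=H_1$ is generated by the pairs $(e,e)$ and $(r,1)$, where $e$ runs over the generators and $r$ over the relators \cite{Mih58}. Call these finitely many elements $h_i$. In the same way, $H_u=\langle H,z_u\rangle$.

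\begin{lemma}\label{groups}
If $u=1$ in $\Gamma_0$, then $z_u\in[H,H]$. Otherwise $H_u\not\simeq H$.
\end{lemma}

\begin{proof}
If $u=1$ in $\Gamma_0$, then $(u,1)\in H$, and $z_u=[(u,1),(y,y)]$.

For any $u$, an element of $H_u$ has nonabelian centraliser if and only if one of its coordinates is trivial. Indeed, $R_u$ is nonabelian, and nontrivial elements of $E$ have cyclic centralisers. These elements generate $R_u\times R_u$, and the quotient by this subgroup is $E/R_u$. So the abstract group $H_u$ determines $E/R_u$.

If $u\neq1$ in $\Gamma_0$, then $[u,y]\neq1$ in $\Gamma$. So $E/R_u$ is a proper quotient of $\Gamma$, and is not isomorphic to $\Gamma$.
\end{proof}

Let $\mathbf x$ list, without repetition, the elements $h_i$, $h_ih_j$ and $1$, with $1$ last. Put
\[
g(u)=(\mathbf x,z_u,z_u).
\]
The length $N$ of this tuple is independent of $u$, and $H(g(u))=H_u$.

\subsection{Main results}

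\begin{thm}\label{main}
Let $\km_0$ be $\QM$ or $\FM_p$. There is an algorithm that assigns to each word $u$ in the generators of $\Gamma_0$ a directed $\km_0$-algebra $A_u$ such that, for every field $\km\supset\km_0$, the following are equivalent:
\begin{enumerate}
\item $u=1$ in $\Gamma_0$.
\item $A_u\otimes\km$ and $A_1\otimes\km$ are derived equivalent.
\item $\Lambda(A_u)\otimes\km$ and $\Lambda(A_1)\otimes\km$ are derived equivalent.
\end{enumerate}
All $A_u$ have the same number of simple modules. If $\km_0=\QM$, they have the same quiver and Cartan matrix, and only four of their defining relations depend on $u$.
\end{thm}

\begin{proof}
In both cases $A_u$ will have the same derived category as $K\rtimes B(g(u))$, for a suitable $K$ with an action of $E\times E$. The implication $(1)\Rightarrow(2)$ then follows from Lemma \ref{groups} and Propositions \ref{slide} and \ref{hurwitz}. The implication $(2)\Rightarrow(3)$ is Rickard's theorem on trivial extensions. For $(3)\Rightarrow(1)$ we may assume that $\km$ is algebraically closed. By Lemma \ref{groups}, it is enough to deduce that $H_u\simeq H$.

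\emph{Case 1: $\km_0=\QM$.} Embed $E$ in $\SL_2(\ZM)$, and let $E\times E$ act on $V=\QM^2\otimes\QM^2$. Since $E$ has trivial centre, $E\times E$ embeds in $\PGL(V)$. Put
\[
A_u=A(g(u)).
\]
The quiver and Cartan matrix do not depend on $u$. Among the relations \eqref{relations}, only the four relations $bv=(z_u^{-1}v)b$ for $i=N-2$ depend on $u$.

A subgroup of finite index in $H$ contains $R'\times R'$ for some $R'$ of finite index in $R$. The group $R'$ is free and nonabelian. It is therefore not solvable, and acts irreducibly on $\km^2$. So $R'\times R'$ acts irreducibly on $V\otimes\km$, and $H$ is strongly irreducible. If (3) holds, Theorem \ref{linearinvariant} gives $H_u\simeq H$.

\emph{Case 2: $\km_0=\FM_p$.} Take $X$ as in Lemma \ref{harbourne}. The variety, its line bundles and the action of $E\times E$ are defined over a finite field $\FM_q$. Form
\[
A_u=A(X,g(u))
\]
over $\FM_q$, and regard it as an $\FM_p$-algebra.

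This construction is effective. The automorphism $z_u$ is a given word in finitely many fixed automorphisms. Cohomology of line bundles on $X$ is computable, so suitable $L_i$ can be found by trying successive powers of an ample bundle. Products in $A_u$ are computed by pulling back and multiplying sections. The number of simple modules is $N$ times the rank of $\EC$.

The group $H$ is torsion free and $[H,H]$ is infinite. So there is $z\in[H,H]$ such that $z,z^2,z^3$ are distinct and do not occur in $\mathbf x$. By \eqref{pairmoves} and two further moves,
\[
(1,z,z)\sim(z,z,1)\sim(z,z^2,z)\sim(z,z^3,z^2).
\]
Together with Proposition \ref{slide}, this gives a tuple $g'\sim g(1)$ with distinct entries and $H(g')=H$.

Now assume (3). The blocks of $\Lambda(A_u)\otimes_{\FM_p}\km$ are the algebras $\Lambda(A(X_\iota,g(u)))$, where $X_\iota$ is the base change of $X$ along an embedding $\iota\colon\FM_q\to\km$. A derived equivalence matches up blocks. So $\Lambda(A(X_\iota,g(u)))$ and $\Lambda(A(X_{\iota'},g'))$ are derived equivalent for some $\iota$ and $\iota'$. By Theorem \ref{geometricinvariant},
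\[
\overline H(X_\iota,g(u))\simeq\overline H(X_{\iota'},g').
\]

The group $H_u$ acts faithfully on $K_0(X_\iota)\otimes\QM$. So the kernel of its action on the semisimplification is a unipotent, and hence nilpotent, normal subgroup. Both projections $H_u\to E$ are surjective, and $E$ has no nontrivial nilpotent normal subgroup. So this kernel is trivial. The same applies to $H$, and we conclude that $H_u\simeq H$.
\end{proof}

Since $\Gamma_0$ has unsolvable word problem, we obtain the following.

\begin{cor}\label{undecidable}
Let $\km$ be any field. No algorithm decides whether a directed $\km$-algebra, given by structure constants in the prime field, is derived equivalent to $A_1\otimes\km$. The same holds for symmetric algebras and $\Lambda(A_1)\otimes\km$. \qed
\end{cor}

\begin{cor}\label{noinvariants}
Let $I_1,I_2,\dots$ be derived invariants of directed algebras. Suppose that some algorithm decides, given $n$, $A$ and $A'$, whether $I_n(A)=I_n(A')$. Then there is a word $u$ such that $A_u$ and $A_1$ agree on every $I_n$ but are not derived equivalent over any field.
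\end{cor}

\begin{proof}
Otherwise, $u\neq1$ in $\Gamma_0$ if and only if $I_n(A_u)\neq I_n(A_1)$ for some $n$. The nontrivial words would then be recursively enumerable. So are the trivial words, and the word problem would be solvable.
\end{proof}

\begin{remark}
Over a finite field there are only finitely many algebras of each dimension. So the last assertion of Theorem \ref{main} cannot hold for $\km_0=\FM_p$.
\end{remark}

\begin{thebibliography}{BBD82}

\bibitem[APS23]{APS23} C.~Amiot, P.-G.~Plamondon and S.~Schroll. A complete derived invariant for gentle algebras via winding numbers and Arf invariants. \emph{Selecta Math.} 29, 2023.

\bibitem[Asa97]{Asa97} H.~Asashiba. A covering technique for derived equivalence. \emph{J. Algebra} 191, 1997.

\bibitem[Aur05]{Aur05} D.~Auroux. A stable classification of Lefschetz fibrations. \emph{Geom. Topol.} 9, 2005.

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100, 1982.

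\bibitem[BB26]{BB26} A.~Bodzenta and A.~Bondal. Highest weight categories via pairs of dual exceptional sequences. arXiv:2601.22004.

\bibitem[CD12]{CD12} S.~Cantat and I.~Dolgachev. Rational surfaces with a large group of automorphisms. \emph{J. Amer. Math. Soc.} 25, 2012.

\bibitem[CHS23]{CHS23} W.~Chang, F.~Haiden and S.~Schroll. Braid group actions on branched coverings and full exceptional sequences. arXiv preprint, 2023.

\bibitem[CW26]{CW26} A.~Cipriani and J.~Woolf. Faithful perversities. arXiv:2604.25465.

\bibitem[CPS88]{CPS88} E.~Cline, B.~Parshall and L.~Scott. Finite dimensional algebras and highest weight categories. \emph{J. Reine Angew. Math.} 391, 1988.

\bibitem[Gab75]{Gab75} P.~Gabriel. Finite representation type is open. In \emph{Representations of Algebras}, Lecture Notes in Math. 488, 1975.

\bibitem[Hap88]{Hap88} D.~Happel. \emph{Triangulated Categories in the Representation Theory of Finite Dimensional Algebras}. Cambridge University Press, 1988.

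\bibitem[Har85]{Har85} B.~Harbourne. Blowings-up of $\PM^2$ and their blowings-down. \emph{Duke Math. J.} 52, 1985.

\bibitem[How81]{How81} J.~Howie. On pairs of $2$-complexes and systems of equations over groups. \emph{J. Reine Angew. Math.} 324, 1981.

\bibitem[HS01]{HS01} B.~Huisgen-Zimmermann and M.~Saor\'in. Geometry of chain complexes and outer automorphisms under derived equivalence. \emph{Trans. Amer. Math. Soc.} 353, 2001.

\bibitem[Kel94]{Kel94} B.~Keller. Deriving DG categories. \emph{Ann. Sci. \'Ecole Norm. Sup.} 27, 1994.

\bibitem[Kel03]{Kel03} B.~Keller. Derived invariance of higher structures on the Hochschild complex. Preprint, 2003.

\bibitem[Kin97]{Kin97} A.~King. Tilting bundles on some rational surfaces. Preprint, 1997.

\bibitem[Kra17]{Kra17} H.~Krause. Highest weight categories and recollements. \emph{Ann. Inst. Fourier} 67, 2017.

\bibitem[Kuz13]{Kuz13} A.~Kuznetsov. A simple counterexample to the Jordan--H\"older property for derived categories. arXiv:1304.0903.

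\bibitem[LM11]{LM11} P.~Le Meur. Topological invariants of piecewise hereditary algebras. \emph{Trans. Amer. Math. Soc.} 363, 2011.

\bibitem[LT05]{LT05} E.~Liberman and M.~Teicher. The Hurwitz equivalence problem is undecidable. arXiv preprint, 2005.

\bibitem[Mar58]{Mar58} A.~A.~Markov. The insolubility of the problem of homeomorphy. \emph{Dokl. Akad. Nauk SSSR} 121, 1958.

\bibitem[Mih58]{Mih58} K.~A.~Mihailova. The occurrence problem for direct products of groups. \emph{Dokl. Akad. Nauk SSSR} 119, 1958.

\bibitem[Mil71]{Mil71} C.~F.~Miller III. \emph{On Group-Theoretic Decision Problems and Their Classification}. Ann. of Math. Studies 68, 1971.

\bibitem[MS71]{MS71} C.~F.~Miller III and P.~E.~Schupp. Embeddings into Hopfian groups. \emph{J. Algebra} 17, 1971.

\bibitem[Nee92]{Nee92} A.~Neeman. The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel. \emph{Ann. Sci. \'Ecole Norm. Sup.} 25, 1992.

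\bibitem[OZ22]{OZ22} S.~Opper and A.~Zvonareva. Derived equivalence classification of Brauer graph algebras. \emph{Adv. Math.} 402, 2022.

\bibitem[Ric89a]{Ric89a} J.~Rickard. Morita theory for derived categories. \emph{J. London Math. Soc.} 39, 1989.

\bibitem[Ric89b]{Ric89b} J.~Rickard. Derived categories and stable equivalence. \emph{J. Pure Appl. Algebra} 61, 1989.

\bibitem[Rou11]{Rou11} R.~Rouquier. Automorphismes, graduations et cat\'egories triangul\'ees. \emph{J. Inst. Math. Jussieu} 10, 2011.

\bibitem[To\"e07]{Toe07} B.~To\"en. The homotopy theory of dg-categories and derived Morita theory. \emph{Invent. Math.} 167, 2007.

\bibitem[Wig23]{Wig23} G.~Wiggins. Stratifications of abelian categories. arXiv preprint, 2023.

\end{thebibliography}

\end{document}
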